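\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}\def\fk{{\mathfrak k}}\def\fm{{\mathfrak m}}
\def\fe{{\mathfrak e}}\def\ff{{\mathfrak f}}
\def\fsl{{\mathfrak{sl}}}\def\fso{{\mathfrak{so}}}
\def\cC{{\mathcal C}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\QQ{{\mathbb Q}}\def\one{{\mathbf 1}}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\s{\sigma}\def\e{\varepsilon}
\def\Om{\Omega}\def\ot{\otimes}\def\op{\oplus}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A universal dimension formula for Lie algebras in tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

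\begin{abstract}
We extend the Landsberg--Manivel formula for the dimensions of the Cartan powers of the adjoint representation from complex simple Lie algebras to Lie algebras in arbitrary tensor categories of characteristic zero that satisfy Vogel's relation. The proof uses neither roots nor a classification. We then use the formula to decide, except at twelve explicit points, for which nonzero parameters such a Lie algebra exists. Only finitely many points of the exceptional line occur. In particular, the tensor category conjectured by Deligne for the exceptional series does not exist.
\end{abstract}

\maketitle

\section{Statement of the main results}

Let $\fg$ be a complex simple Lie algebra, and let $2t$ be the eigenvalue of a Casimir operator on $\fg$. Vogel \cite{V1,V2} found three numbers $\a,\b,\g$ with sum $t$ such that the Casimir eigenvalues on $S^2\fg$ are among $0$, $4t-2\a$, $4t-2\b$, $4t-2\g$. He proposed to view them as the parameters of a universal Lie algebra, living in a tensor category. By computing with diagrams he obtained
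\begin{equation}\label{dimg}
\dim\fg=\frac{(\a-2t)(\b-2t)(\g-2t)}{\a\b\g},
\end{equation}
together with the dimensions of certain modules $Y_2(\a)\subset S^2\fg$ and $Y_3(\a)\subset S^3\fg$. The main theorem of Landsberg and Manivel \cite{LM} continues this sequence. For a suitable ordering of the parameters, $Y_k(\a)$ is the $k$-th Cartan power of $\fg$, and their formula can be written
\begin{equation}\label{LM}
\dim Y_k(\a)=\dim\fg\;\prod_{j=1}^{k-1}
\frac{(2t-(2j+1)\a)(2t-(j-1)\a)(2t-\b-j\a)(2t-\g-j\a)}
{-(j+1)\a\,(2t-(2j-1)\a)(\b-j\a)(\g-j\a)}.
\end{equation}
Their proof inspects each root system and applies Weyl's formula. They leave open the problem of saying in what sense the modules $Y_k$ are themselves universal. Later work has added quantum dimensions \cite{M2} and further families of modules \cite{AM,AIKM,I}, again for simple Lie algebras. See \cite{KS} for a recent account of the diagrammatic approach.

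In this paper we prove \eqref{LM} in the generality that Vogel had in mind, and we determine how far this generality reaches.

Fix a field $K$ of characteristic zero. A {\it tensor category} will be a $K$-linear, additive, idempotent complete, symmetric monoidal category. It need not be abelian or have finite dimensional Hom spaces. A {\it quadratic Lie algebra} is a Lie algebra $\fg$ in such a category, with an invariant symmetric form $(\,,)$ making it self-dual. We write $\sum\e_i\ot\e^i$ for the coevaluation. On $\fg\ot\fg$ we have the flip $\s$ and the operators
$$\Om=\sum\ad\e_i\ot\ad\e^i,\qquad \Pi(a\ot b)=(a,b)\sum\e_i\ot\e^i.$$
Let $\a,\b,\g\in K$ be nonzero and $t=\a+\b+\g$. A {\it Vogel algebra of type} $(\a,\b,\g)$ is a nonzero quadratic Lie algebra such that
\begin{equation}\label{vogel}
\sum\ad\e_i\ad\e^i=2t,\qquad
(\Om+\a)(\Om+\b)(\Om+\g)\frac{1+\s}2=\a\b\g\,\Pi.
\end{equation}
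Vogel showed that the complex simple Lie algebras satisfy these relations.

\begin{theorem}\label{main}
Let $\fg$ be a Vogel algebra of type $(\a,\b,\g)$, and let $k\ge1$. Suppose that
$$j\a\notin\{\b,\ \g,\ t,\ 2t/3,\ t+\a/2\}\qquad\text{for }1\le j<k.$$
Then the operators $\Om_{ij}+\a$ have a common kernel $Y_k(\a)$ in $S^k\fg$, which is a direct summand. It is the image of an explicit projector, a polynomial in the $\Om_{ij}$ with coefficients in $\QQ(\a,\b,\g)$. Its Casimir eigenvalue is $2kt-k(k-1)\a$, and its dimension is given by \eqref{LM}.
\end{theorem}

Since \eqref{vogel} is symmetric, the theorem applies equally to $Y_k(\b)$ and $Y_k(\g)$. For a complex simple Lie algebra one may take $\a=-2$ and $\b,\g>0$. The hypothesis then holds for every $k$, and we recover \eqref{LM} with no case by case check. Some hypothesis is needed in general, because \eqref{LM} has poles, and because it gives $\dim Y_4(12)=-3875$ for $\fe_8$. Propositions \ref{qk} and \ref{trace} give a version without denominators that holds for all parameters.

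The formula shows that the $Y_k(\a)$ are usually all nonzero, and this turns out to restrict the parameters severely.

\begin{theorem}\label{range}
There is a Vogel algebra of each of the following types, whenever $\a\b\g\ne0$:
$$\begin{array}{ccc}
Series & Lie\ algebra & Parameters\\[1mm]
SL & \fsl_n & \a+\b=0\\
OSP & \fso_n & 2\a+\b=0\\
A_1 & \fsl_2 & \a+t=0\\
D & \text{abelian of dimension one} & t=0\\
 & \fg_2 & (-2,\,10/3,\,8/3)\\
 & \ff_4 & (-2,\,5,\,6)\\
 & \fe_6 & (-2,\,6,\,8)\\
 & \fe_7 & (-2,\,8,\,12)\\
 & \fe_8 & (-2,\,12,\,20)
\end{array}$$
Conversely, up to scaling and permutation, the type of any Vogel algebra is in this table or is one of the twelve points $(m,n,2m+2n)$, with $m,n$ coprime integers and $1\le m\le n\le6$.
\end{theorem}

The five exceptional algebras lie on the line $\g=2\a+2\b$, and they satisfy the stronger relations
\begin{equation}\label{exc}
\sum\ad\e_i\ad\e^i=6(\a+\b),\qquad(\Om+\a)(\Om+\b)(1+\s)=-\a\b\,\Pi.
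\end{equation}
These express the decomposition $S^2\fg=\one\op Y_2(\a)\op Y_2(\b)$, with its Casimir eigenvalues and with \eqref{dimg}. Deligne \cite{D2} conjectured that their representation theory is obtained by specialization from a tensor category in which $\a/\b$ is an indeterminate, generated by a Lie algebra with this decomposition. See \cite{CdM,W2} for computations in low tensor powers, and \cite{MST} for a stronger form of the conjecture.

\begin{corollary}\label{deligne}
Let $\a,\b\in K$ be nonzero, with $\a/\b\notin\QQ$. Every quadratic Lie algebra satisfying \eqref{exc} is zero. In particular, Deligne's conjecture is false.
\end{corollary}

\begin{remark}
A theorem of Vogel, recalled in \S\ref{zerodiv}, confines the parameters to the lines of the table and the exceptional line. The new part of Theorem \ref{range} concerns the exceptional line. That part, and hence the corollary, does not use Vogel's theorem. The closest earlier results concern the first two rows of Freudenthal's magic square. Thurston \cite{T} found by computer that the corresponding diagram categories exist for only finitely many parameters, and Westbury \cite{W1} recently gave a certified computation of this fact.
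\end{remark}

\noindent{\bf Overview.}
Theorem \ref{main} is proved in \S\S2--4, with a generic extremal point in place of a highest root vector. As a consequence, an $\fsl_2$-triple of extremal points can be adjoined to the category without making it zero. In \S5 we adjoin two commuting triples, and find an obstruction in the resulting double grading. Theorem \ref{range} follows in \S6.

\medskip
\noindent{\bf Further questions and comments.}
We have not been able to decide whether the twelve remaining points occur. They give $\dim\fg\le-242$; compare the points of negative dimension in \cite{M1}. Six of them cannot occur in a rigid abelian tensor category (Remark \ref{six}). We expect that none of them occurs.

It is asked in \cite{LM} whether the intermediate Lie algebras belong to Vogel's plane. The one between $\fe_7$ and $\fe_8$ has parameters $(-2,10,16)$. By Theorem \ref{range}, no Vogel algebra has this type.

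\section{The role of extremal points}

\subsection{How to compute}
A formula that is multilinear in its variables stands for an equality of morphisms, and traces are categorical traces. We put $a^*=(a,\cdot)$ and identify the tensor $a\ot b$ with the operator $ba^*$. Thus a tensor $w$ has values $w(z)$, and $(w,w')=\tr(w^Tw')$. Let $\Om_-=\Om(1-\s)/2$. The invariance of the form and the Jacobi identity give
\begin{equation}\label{omega}
\Om(a\ot b)=-\ad b\ad a,\qquad \Om_-(a\ot b)=\tfrac12\ad[a,b].
\end{equation}
On operators, $\Om\Phi=-\sum\ad\e_i\,\Phi\ad\e^i$. So the second formula says that for every skew operator $\Phi$,
\begin{equation}\label{jacobi}
\sum\ad\e_i\,\Phi\ad\e^i=\tfrac12\ad\Phi^\flat,\qquad\text{where }(\Phi^\flat,a)=\tr(\ad a\;\Phi).
\end{equation}
If the Casimir operator of $\fg$ is $2t$, it follows that
\begin{equation}\label{basic}
\begin{gathered}
\tr(\ad a\ad b)=2t(a,b),\qquad\tr(\ad a\ad b\ad c)=t([a,b],c),\\
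\Om\,\Om_-=-t\,\Om_-,\qquad\Om\,\Pi=-2t\,\Pi.
\end{gathered}
\end{equation}

From now on $\fg$ is a Vogel algebra in a tensor category $\cC$, and we scale the form so that $\a=-2$. Then $t=\b+\g-2$. With $R=(\Om-2)(1+\s)/2$, we have
\begin{equation}\label{R}
\Om=1+\s+R+\Om_-,\qquad R(\Om+\b)(\Om+\g)=-2\b\g\,\Pi.
\end{equation}
Composing \eqref{vogel} with $\Pi$ shows that the difference of the two sides of \eqref{dimg} kills $\Pi$. By duality it kills the identity of $\fg^{\ot2}$. It therefore kills the identity of $\fg$, which is a retract of $\fg^{\ot3}$. In any formula with a free variable in $\fg$, we may thus replace $\dim\fg$ by the scalar
$$d=(t+1)(2t-\b)(2t-\g)/\b\g.$$

\subsection{Generic extremal points}
A {\it point} of $\fg$ is a morphism $x:\one\to\fg$. We call it {\it extremal} if $\Om(x\ot x)=2\,x\ot x$. Writing $E=\ad x$, this means that $E^2=-2xx^*$. Expanding $\ad(E^2a)=[E,[E,\ad a]]$, we get Premet's identity (see \cite{CSUW}):
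\begin{equation}\label{premet}
E[a,Ez]=(x,z)Ea+(x,a)Ez-(x,[a,z])\,x.
\end{equation}

There may be no nonzero points in $\cC$, so we adjoin one, as in Deligne's use of base change \cite{D1}. Keep the objects of $\cC$, and take as morphisms $M\to N$ of degree $k$ the morphisms $M\ot S^k\fg\to N$ of $\cC$, composed like polynomial maps. The identity of $\fg$ becomes a point $x$ of degree one. Let $\cC[x]$ be the quotient by the tensor ideal generated by $(\Om-2)(x\ot x)$. A morphism of degree $k$ vanishes in $\cC[x]$ exactly when it has the form $A\circ(\Om_{12}-2)$ on $M\ot S^k\fg$. Hence:

\begin{quote}
$(*)$\quad An identity of degree $k$ in $\cC[x]$ remains true when $x^{\ot k}$ is replaced by any morphism to $S^k\fg$ that is killed by $\Om_{12}-2$.
\end{quote}

\subsection{Functions of an extremal point}
We call morphisms $s:M\to\one$ and $G:M\to\fg$ of $\cC[x]$ {\it scalar} and {\it vector functions}. The object $M$ carries auxiliary variables, which are treated as constants. Let $\fg$ act on functions by $\rho(a)G=dG([x,a])$. This is well defined because $\Om$ is invariant. In degree $k$, the Casimir operator of $\rho$ is the scalar $c_k=2kt+2k(k-1)$. Let $s'$ be the gradient of a polynomial representing $s$, and put
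$$\nabla s=\sum(\rho(\e_i)s)\,\e^i=-Es',\qquad \dv G=\sum(\e^i,\rho(\e_i)G),\qquad XG=\sum[\e^i,\rho(\e_i)G].$$
A vector function of degree $k$ is the contraction of $x^{\ot k}$ with a tensor in $\fg^{\ot k}\ot\fg$. On such tensors, $X$ is the operator $\sum_{j\le k}\Om_{j,k+1}$. We have the Leibniz rule
\begin{equation}\label{leibniz}
X(sG)=s\,XG+[\nabla s,G].
\end{equation}

\begin{lemma}\label{three}
For vector functions $sx$, $\nabla s$, $EG$ of degree $k$, we have
$$(X+2k+2t-2)(sx)=0,\qquad(X+t)\nabla s=0,$$
$$(X+k+t)EG=-\nabla(x,G)-(\dv G)\,x.$$
\end{lemma}

\begin{proof}
The action $\rho+\ad$ on vector functions of degree $k$ has Casimir operator $c_k+2t+2X$. The maps $s\mapsto sx$, $\nabla$ and $E$ are equivariant, and $c_k-c_{k-1}=2(2k+t-2)$. This gives the first two formulas, and also $XEG=E(X-2k-t+2)G$.

Since $E$ is skew, $XG=\sum[dG(\e_i),E\e^i]$. As $G$ has degree $k-1$, \eqref{premet} gives
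$$EXG=(k-1)EG+E\big((x,G)'-G\big)-(\dv G)\,x,$$
and the third formula follows.
\end{proof}

\section{The Casimir eigenvalues of $Y_k\ot\fg$}

\subsection{A polynomial identity}
Let
$$P_k(X)=(X-k+1)(X+\b)(X+\g)(X+t)(X+k+t)(X+2k+2t-2).$$
For a simple Lie algebra, the roots of $P_k$ account for the eigenvalues of $X$ on the complement of $Y_{k+1}$ in $Y_k\ot\fg$; see \cite{I} for identities of this kind. We obtain them from a filtration, in the spirit of \cite{CS}.

\begin{lemma}\label{kill}
Let $s$ be a scalar function of degree $k-1$, and let $w$ be a constant tensor in $\fg\ot\fg$. If $w$ is in the image of $R$, then $Ew(x)=0$. If $w$ is in the image of $R$ or is skew, then $P_k(X)$ kills $s\,w(x)$.
\end{lemma}

\begin{proof}
If $w$ is in the image of $R$, the function $(w,x\ot x)$ is zero, and $2w(x)$ is a gradient of it. Applying $\nabla$ gives $Ew(x)=0$.

Let $\cN$ consist of the functions of degree $k$ of the form $EG+sx$. Let $\cM$ be spanned by $\cN$ and the functions $s\,w(x)$ with $w$ in the image of $R$. Here we allow auxiliary variables to be specialized or contracted. By Lemma \ref{three}, $\cN$ is stable under $X$ and is killed by the product of the last three factors of $P_k$. For any $w$, \eqref{leibniz} and \eqref{omega} give
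$$X(s\,w(x))-s\,(\Om w)(x)=[w(x),Es']=\Om(s'\ot w(x))(x).$$

If $w$ is in the image of $R$, this equals $E[w(x),s']$, which lies in $\cN$. So, modulo $\cN$, the operator $X$ acts by applying $\Om$ to $w$. Since $(\Pi w)(x)$ is a multiple of $x$, \eqref{R} shows that $(X+\b)(X+\g)\cM\subset\cN$.

Now let $w$ be skew. Then $s\,(\Om w)(x)\in\cN$ by \eqref{omega}. Moreover, \eqref{R} and \eqref{omega} give $\Om(a\ot b)(x)\equiv(x,a)b+(x,b)a$ modulo $\cM$. Since $(x,s')=(k-1)s$ and $(x,w(x))=0$, we conclude that $(X-k+1)(s\,w(x))\in\cM$.
\end{proof}

\subsection{The projectors}
Define endomorphisms $q_k$ of $\fg^{\ot k}$ and scalars $n_k$ by
$$q_1=1,\qquad q_{k+1}=(q_k\ot1)\,P_k\Big(\sum_{j\le k}\Om_{j,k+1}\Big),\qquad n_k=\prod_{j=1}^{k-1}P_j(2j).$$
Note that
\begin{equation}\label{P2j}
P_j(2j)=2(j+1)(2j+\b)(2j+\g)(2j+t)(3j+t)(2j+t-1).
\end{equation}
The hypothesis of Theorem \ref{main} is therefore that $n_k\ne0$.

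\begin{proposition}\label{qk}
The operator $q_k$ is self-adjoint and is unchanged by composition with any permutation of the factors. It satisfies $q_k\Om_{ij}=\Om_{ij}q_k=2q_k$ and $q_k^2=n_kq_k$.
\end{proposition}

\begin{proof}
Assume this for $q_k$. As $q_k$ is $\fg$-invariant, $q_k\ot1$ commutes with $X$, so $q_{k+1}$ is self-adjoint and absorbs the permutations of the first $k$ factors. By $(*)$ and self-adjointness, $q_k\ot1$ kills every tensor whose contraction with $x^{\ot k}$ is zero. Lemma \ref{kill} therefore gives
$$q_{k+1}(1-\s_{k,k+1})=0,\qquad q_{k+1}R_{k,k+1}=0.$$
Hence $q_{k+1}$ absorbs all permutations, and each $\Om_{ij}$ acts on it as $2$. Since $q_{k+1}$ is a polynomial in the $\Om_{ij}$, the last formula follows.
\end{proof}

\section{Proof of the dimension formula}

Everything will follow from a trace computation. Put
$$\nu_k=2(2k+t)(3k+t)(2k+t+1)(k+t-1)(2k+2t-\b)(2k+2t-\g).$$

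\begin{proposition}\label{trace}
For all $k\ge1$ we have $\tr q_{k+1}=\nu_k\tr q_k$. If $n_k\ne0$, the partial trace of $q_{k+1}$ over the last factor is $\nu_kq_k$.
\end{proposition}

\subsection{A pair of extremal points}
We work in $\cC[x,y]$, where both $x$ and $y$ are extremal. The operators $X$, $\nabla$ and $\dv$ act on $x$ only. Put $F=\ad y$, $u=(x,y)$ and $H=[x,y]$. Then
$$[H,x]=2ux,\quad[H,y]=-2uy,\quad(H,H)=2u^2,\quad\nabla u=-H,\quad\dv H=-2tu.$$
For an endomorphism $Z$ of $\fg\ot\fg$, let $Z^\circ$ be the operator $z\mapsto Z(y\ot z)(x)$. For each $Z$ in the table below, we have
$$\tr Z^\circ=\tau u,\qquad\tr(\ad a\;Z^\circ)=\kappa\,(a,H),\qquad FZ^\circ x=-ruH,$$
with the constants indicated:
$$\begin{array}{c|cccccc}
Z&1&\s&\Pi&\Om&\Om_-&\Om^2\\ \hline
Z^\circ&u&yx^*&xy^*&-\ad H&-EF/2&B\\
\tau&d&1&1&0&-t&4t^2\\
\kappa&0&-1&1&-2t&-t/2&t^2\\
r&1&0&1&-2&-1&2t+4
\end{array}$$
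The first five columns follow at once from \eqref{omega} and \eqref{basic}. In the last one,
$$(Bz,v)=(\Om(y\ot z),\Om(x\ot v))=\tr(EF\ad z\ad v).$$
This gives $\tau$. We get $\kappa$ from $\sum\ad\e_i\ad[\e^i,a]=t\ad a$. We get $r$ from $EFE=Hx^*+uE-xH^*$, which is \eqref{premet}.

Since $R=\Om-\Om_--1-\s$ and $R\Om=\Om^2-2\Om+(t+2)\Om_-$, we deduce that
\begin{equation}\label{constants}
\begin{aligned}
(\tau,\kappa,r)&=(t-d-1,\ 1-3t/2,\ -2)&&\text{for }Z=R,\\
(\tau,\kappa,r)&=(3t^2-2t,\ t^2/2+3t,\ t+6)&&\text{for }Z=R\Om.
\end{aligned}
\end{equation}

\subsection{The trace}
Put $[Z]=u^{k-1}Z^\circ$. We regard it as a vector function of degree $k$, with auxiliary variable $z$.

\begin{lemma}\label{computation}
We have $\tr\big(P_k(X)[1]\big)=\nu_ku^k$.
\end{lemma}

\begin{proof}
By \eqref{leibniz},
$$X[Z]=[\Om Z]-(k-1)u^{k-2}\ad H\;Z^\circ.$$
Thus $X[1]=k[\Om]$ and $X[\s]=[\Om\s]+2(k-1)[\s]$. So $J=[1]+k[\s]$ satisfies $(X-2k)J=2k[R]$. By Lemma \ref{kill}, $P_k(X)$ kills $[1]-[\s]$. Writing $P_k(X)=P_k(2k)+(X-2k)P^\sharp(X)$, we obtain
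\begin{equation}\label{sharp}
(k+1)P_k(X)[1]=P_k(X)J=P_k(2k)J+2k\,P^\sharp(X)[R].
\end{equation}

Let $Z$ be a linear combination of $R$ and $R\Om$, and put $G_Z=u^{k-2}FZ^\circ$. (For $k=1$, all the terms involving $G_Z$ are omitted.) By Lemma \ref{kill}, $EZ^\circ=0$. Hence $\ad H\,Z^\circ=EFZ^\circ$ and $x^*G_Z=0$. Put $T_Z=-x\,\dv G_Z$. Lemma \ref{three} gives
\begin{equation}\label{matrix}
X[Z]=[\Om Z]-(k-1)EG_Z,\qquad(X+k+t)EG_Z=T_Z,
\end{equation}
and shows that $X+2k+2t-2$ kills $T_Z$ and $[\Pi]$. Moreover, $G_Zx=-ru^{k-1}H$, so that
$$\tr EG_Z=2\kappa u^k,\qquad\tr T_Z=\tr(G_ZE)-\dv(G_Zx)=\big(2\kappa-2(k+t-1)r\big)u^k.$$

Together with \eqref{R}, these formulas describe $X$ on the seven generators
$$[R],\quad[R\Om],\quad EG_R,\quad EG_{R\Om},\quad T_R,\quad T_{R\Om},\quad[\Pi]$$
by a block triangular matrix annihilated by $P_k$. They describe $u^{-k}\tr$ by a linear form. All the entries are Laurent polynomials in $\b,\g$. So the trace of $P^\sharp(X)[R]$ is given by a Laurent polynomial, which we may compute from this matrix over the field of rational functions in two indeterminates $\b,\g$. Over that field $P^\sharp(X)=P_k(2k)(2k-X)^{-1}$. Let $\ell$ be the linear form $u^{-k}\tr\circ(2k-X)^{-1}$. By \eqref{sharp}, the constant that we want is
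\begin{equation}\label{want}
\frac{P_k(2k)}{k+1}\big(d+k+2k\,\ell[R]\big).
\end{equation}

Now take $Z=R(\Om+2k+t+2)$. By \eqref{constants}, its constants are
$$\tau=(2k+t+2)(t-d-1)+3t^2-2t,\qquad r=2-4k-t,\qquad\kappa=r-(3k+t)(t-2).$$
By \eqref{R} and \eqref{matrix},
$$(2k-X)[Z]=(2k+\b)(2k+\g)[R]+2\b\g[\Pi]+(k-1)EG_Z.$$
Put $D=2k+t-1$. Then $\ell[\Pi]=1/(2D)$ and
$$\ell(EG_Z)=\frac1{3k+t}\Big(2\kappa+\frac{\kappa-(k+t-1)r}D\Big)=2-2t+\frac2D.$$
Therefore
$$(2k+\b)(2k+\g)\,\ell[R]=\tau+2(k-1)(t-1)-\frac{\b\g+2(k-1)}D.$$
We have $(2k+\b)(2k+\g)=2k(2k+t+2)+\b\g$ and $d\b\g=(t+1)(2t^2-4t+\b\g)$. It follows that $(2k+\b)(2k+\g)(d+k+2k\,\ell[R])$ equals
\begin{multline*}
\b\g\Big(k+t+1-\frac{2k}D\Big)+2(k+t)(k+t-1)(2k+t)-4t-\frac{4k(k-1)}D\\
=\frac{(2k+t+1)(k+t-1)}D\,\big(\b\g+2(k+t)(2k+t-2)\big).
\end{multline*}
The last factor is $(2k+2t-\b)(2k+2t-\g)$. By \eqref{P2j}, the expression \eqref{want} equals $\nu_k$.
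\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}]
Write the partial trace of $P_k(X)$ over the last factor as $\nu_k+\Theta$. The operator $\Theta$ on $\fg^{\ot k}$ commutes with $q_k$, and the partial trace of $q_{k+1}$ is $q_k(\nu_k+\Theta)$. Lemma \ref{computation} says that $(x^{\ot k},\Theta\,y^{\ot k})=0$ in $\cC[x,y]$. This means that, after symmetrizing on both sides, $\Theta$ agrees with an operator $A(\Om_{12}-2)+(\Om_{12}-2)A'$. By Proposition \ref{qk}, $\tr(q_k\Theta)=0$ and $n_kq_k\Theta=q_k\Theta q_k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The operator $q_k/n_k$ is a projector. Its image lies in $S^k\fg$ and is killed by all the $\Om_{ij}-2$. Conversely, by the definition of $q_k$, it fixes every morphism killed by all the $\Om_{ij}-2$. So its image is the required kernel, and the Casimir eigenvalue there is $c_k$. By Proposition \ref{trace}, the dimension is $\dim\fg\,\prod_{j=1}^{k-1}\nu_j/P_j(2j)$, which is \eqref{LM} for $\a=-2$.
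\end{proof}

\subsection{Adjoining an $\fsl_2$-triple}
The rest of the paper rests on the following consequence of the formula.

\begin{corollary}\label{adjoin}
Let $\fg$ be a Vogel algebra of type $(-2,\b,\g)$. Suppose that none of
$$\b/2,\qquad\g/2,\qquad t-\b/2,\qquad t-\g/2,\qquad t-1$$
is a negative integer. Then there is a $K$-linear symmetric monoidal functor to a nonzero tensor category in which $\fg$ has extremal points $e,f$ with $(e,f)=1$.
\end{corollary}

\begin{proof}
The hypothesis implies that all the $n_k$ and $\nu_k$ are nonzero. Divide $\cC[x,y]$ by $1-u$ and split the idempotents. If the result were zero, $1-u$ would be invertible in the graded ring of endomorphisms of $\one$ in $\cC[x,y]$. So $u^k=0$ for some $k\ge1$. The argument used for Proposition \ref{trace}, applied to the identity in place of $\Theta$, then gives $q_k^2=0$. Hence $q_k=0$. Taking partial traces, we find that $\nu_1\cdots\nu_{k-1}$ kills the identity of $\fg$. This is impossible since $\fg\ne0$.
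\end{proof}

\section{Gradings}

For simple Lie algebras, the gradings of this section appear in \cite[\S\S2--5]{LM}, as does the passage from $(\b,\g)$ to $(\b,\g-\b)$. We need to derive their properties from \eqref{vogel} alone.

\subsection{The centralizer of a triple}
Suppose that $\cC\neq0$ and that $\fg$ has extremal points $e,f$ with $(e,f)=1$. Put $H=[e,f]$, $E=\ad e$ and $F=\ad f$. Then $(e,H,f)$ is an $\fsl_2$-triple, $(H,H)=2$, and $E^3=0$. The quotient of $U(\fsl_2)$ by the ideal generated by $e^3$ is a product of matrix algebras of sizes $1,2,3$. So $\fg$ splits into isotypic components, and $\ad H$ defines a grading
$$\fg=Kf\op\fg_{-1}\op(KH\op\fh)\op\fg_1\op Ke.$$
Here $\fh$ is the centralizer of the triple, and the extreme terms are the images of $F^2$ and $E^2$. Put $V=\fg_1$. From $\tr(\ad H)^2=4t$ we get $\dim V=2t-4$.

We extend each operator on $V$ to $\fg_1\op\fg_{-1}$ so that it commutes with $\fsl_2$, and by zero to the rest of $\fg$. We call it symmetric if this extension is symmetric. The action of $a\in\fh$ on $V$ is again denoted by $a$. Its extension is skew, so $\tr_Va=0$.

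\begin{lemma}\label{V}
For a symmetric operator $\phi$ on $V$, we have $\sum_\fh\e_i\phi\,\e^i=\frac12(\phi+\tr_V\phi)$. In particular, the Casimir operator of $\fh$ acts on $V$ as $(\dim V+1)/2$. This holds in any quadratic Lie algebra with such a triple.
\end{lemma}

\begin{proof}
Apply \eqref{jacobi} to the skew operator $\Phi=\phi E$, for which $\Phi^\flat=(\tr_V\phi)e$. Only the $\e_i$ of degree zero contribute to the component $\fg_{-1}\to\fg_1$ of the left hand side. This component is $(\sum_\fh\e_i\phi\,\e^i-\phi/2)E$.
\end{proof}

Define a symmetric, $\fh$-invariant operator $I$ on $\fh$ by $(Ia,b)=\tr_V(ab)$. By \eqref{basic}, the Casimir operator of $\fh$ on itself is $2t-2I$.

\begin{lemma}
We have $(I-\b)(I-\g)=0$.
\end{lemma}

\begin{proof}
For $a\in\fh$, consider the symmetric operators $A_a=ea^*+ae^*$ and $B_a=E\ad a$. By \eqref{omega}, $\Om A_a=-2B_a$. The operator $\Om B_a$ is symmetric of degree two, so it is determined by its component $\fg_{-1}\to\fg_1$ and its value at $f$.

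The Casimir operators of $\fh$ on $V$ and on $\fh$ give $\sum_\fh\e_ia\e^i=(I-\frac32)a$ on $V$. So the component is that of $B_{(2-I)a}$. For $z\in\fg_0$ we have
$$((\Om B_a)(f),z)=(B_a,\Om(f\ot z))=-\tr(E\ad a\ad z\;F),$$
so the value at $f$ is $-Ia$. Thus $\Om B_a=-A_{Ia}+B_{(2-I)a}$.

It follows that $(\Om-2)A_a=-2(A+B)_a$ and $\Om(A+B)_a=-(A+B)_{Ia}$. Now apply \eqref{vogel} to $A_a$, which is killed by $\Pi$, and evaluate at $f$.
\end{proof}

Suppose that $\b\ne\g$. Then $\fh$ is the orthogonal sum of the ideals $\fk=\ker(I-\b)$ and $\ker(I-\g)$. The Casimir operator of $\fk$ is $2t'$, where $t'=\g-2$. We have $\dim\fh=d-4t+5$ and $\tr I=(t-\frac32)(2t-4)$. Hence
\begin{equation}\label{dimk}
(\g-\b)\dim\fk=\g\dim\fh-\tr I=(\g-1)(2\g-\b-4)(\b+\g-4)/\b.
\end{equation}

\begin{proposition}\label{descent}
Suppose that $\g\ne\b$, that $\g\ne-4$, and that the right hand side of \eqref{dimk} is nonzero. Then $\fk$ is a Vogel algebra of type $(-2,\b,\g-\b)$. If moreover $\g-\b\ne-2$, every extremal point $x$ of $\fk$ with $(x,x)=0$ is extremal in $\fg$.
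\end{proposition}

\begin{proof}
Let $\Om'$ and $\Pi'$ be the operators of $\fk$, restricted to $S^2\fk$. For $w=\frac12(a\ot b+b\ot a)$ in $S^2\fk$, let $\widehat w$ be the symmetric operator $\frac12(ab+ba)$ on $V$. Then $\tr_V\widehat w=\b\tr w$, and $\Om w=\Om'w-\widehat w$ by \eqref{omega}.

The map $w\mapsto\widehat w$ commutes with the Casimir operator of $\fh$. That operator is $4t'+2\Om'$ on $S^2\fk$, and by Lemma \ref{V} it sends $\widehat w$ to $(2t-4)\widehat w-\tr_V\widehat w$. Hence
\begin{equation}\label{hat}
\widehat{\Om'w}=(\b-\g)\,\widehat w-\tfrac\b2\tr w.
\end{equation}
For $w=x\ot x$ this gives $(2+\g-\b)\widehat w=0$, which proves the last assertion.

Define $Q$ on $S^2\fk$ by $(Qw,w')=(\widehat w,\widehat{w'})=2\tr_V(\widehat w\,\widehat{w'})$. By \eqref{hat},
\begin{equation}\label{Q}
Q\Om'=\Om'Q=(\b-\g)Q-\b^2\Pi'.
\end{equation}
The Casimir operator of $\fsl_2$ acts on $\fg_{\pm1}$ as $3/2$. So Lemma \ref{V} gives $(\Om\widehat w,\widehat{w'})=-((2Q+\b^2\Pi')w,w')$. It follows that the compressions of $\Om$, $\Om^2$, $\Om^3$ to $S^2\fk$ are
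$$\Om',\qquad\Om'^2+Q,\qquad\Om'^3+2Q\Om'-2Q-\b^2\Pi'.$$
With $c=3\b-\g-4$, the compression of \eqref{vogel} is therefore
\begin{equation}\label{compress}
(\Om'-2)(\Om'+\b)(\Om'+\g)=-cQ+(3\b^2-2\b\g)\Pi'.
\end{equation}

We must show that the operator
$$\Upsilon=(\Om'-2)(\Om'+\b)(\Om'+\g-\b)+2\b(\g-\b)\Pi'$$
vanishes. By \eqref{Q}, \eqref{compress} and $\Om'\Pi'=-2t'\Pi'$, we have
$$(\Om'+\g)\Upsilon=\big(c\b^2+(3\b^2-2\b\g)(4-\b-\g)+2\b(\g-\b)(4-\g)\big)\Pi'=0.$$
On the other hand, \eqref{compress} shows that, as a tensor in $\fk^{\ot4}$,
$$\Upsilon=-cQ-\b\,\Om'^2-\b(\b-2)\,\Om'+\b^2(1+\s+\Pi').$$

We claim that this tensor is totally symmetric. The last term is. Let $M$ be an orthogonal $\fk$-module with $\tr_M(ab)=\iota\,(a,b)$, and consider the form
$$Q_M(a_1,a_2,a_3,a_4)=\tfrac14\tr_M\big((a_1a_2+a_2a_1)(a_3a_4+a_4a_3)\big).$$
Subtracting the form with $a_2,a_3$ exchanged leaves
$$\tfrac12\tr_M(a_1[a_2,a_3]a_4)=-\tfrac\iota4([a_2,a_3],[a_1,a_4]).$$
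The form of $\Om'$ is $\frac12([a_1,a_3],[a_2,a_4])+\frac12([a_2,a_3],[a_1,a_4])$. By the Jacobi identity, the same difference for it is $\frac32([a_2,a_3],[a_1,a_4])$. Thus $Q_M+\frac\iota6\Om'$ is totally symmetric. For $M=\fg_1\op\fg_{-1}$ we have $Q_M=Q$ and $\iota=2\b$. For $M=\fk$ we have $Q_M=\Om'^2$ and $\iota=2t'$. Since $c+t'=3(\b-2)$, the claim follows.

The tensor $\Upsilon$ is $\fk$-invariant, so $(\Om'_{12}+\Om'_{13}+\Om'_{14})\Upsilon=-2t'\,\Upsilon$. By symmetry, each term on the left is $-\g\Upsilon$. Hence $(\g+4)\Upsilon=0$. Finally, $\fk\ne0$ by \eqref{dimk}.
\end{proof}

\subsection{The double grading}
The next argument is a Fierz identity, of the kind that restricts the dimension in supersymmetric Yang--Mills theory \cite{KT}. It is close in spirit to Rost's tensorial proof of Hurwitz's theorem \cite{R}.

\begin{proposition}\label{fierz}
Keep the triple $(e_1,H_1,f_1)=(e,H,f)$. Suppose that $\b\ne\g$, and that $\fk$ has points $e_2,f_2$, extremal in $\fg$, with $(e_2,f_2)=1$. Then
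$$\b\in\{1,2,3,4,5,6,8\},\qquad\text{or}\quad\g=4,\qquad\text{or}\quad\g=4\b-28.$$
\end{proposition}

\begin{proof}
Put $H_2=[e_2,f_2]$ and $F_i=\ad f_i$. The two triples commute and define a double grading $\fg_{i,j}$. Apart from the four lines spanned by the $e_i$ and $f_i$, we have $|i|,|j|\le1$. Write $\fg_{0,0}=KH_1\op KH_2\op\fm$, where $\fm$ centralizes both triples, and let $W=\fg_{1,1}$.

Since $2\dim W=\tr_V(H_2^2)=(IH_2,H_2)$, we have $\dim W=\b$. So $\fg_{\pm1,0}$ and $\fg_{0,\pm1}$ have dimension $2t-4-2\b=2\g-8$. Apply Lemma \ref{V} to each triple, inside the centralizer of the other. It shows that the Casimir operator of $\fm$ acts on these four objects as $\g-7/2$.

\smallskip
{\it The module $W$.} For $w\in W$ put $w^-=F_1F_2w$. The form $\langle w,w'\rangle=(w,w'^-)$ is symmetric, nondegenerate and $\fm$-invariant. Let $\sum w_\mu\ot w^\mu$ be its coevaluation. Since $[W,W]=0$, \eqref{omega} shows that $\Om$ kills $\wedge^2W$. The component in $W\ot W$ of this identity is $(\Om_\fm+1)(1-\s)=0$. Its partial trace shows that the Casimir operator of $\fm$ is $\b-1$ on $W$. On $\wedge^lW$ it is therefore $l(\b-1)-l(l-1)=l(\b-l)$.

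\smallskip
{\it A Clifford module.} Pairing with $f_2$ and with $f_1$, we find
$$[w,F_1w']=-\langle w,w'\rangle e_2,\qquad[w',F_2w]=-\langle w,w'\rangle e_1.$$
Apply $F_2$ to the first equation and $F_1$ to the second, and add. The result is
$$[w,w'^-]+[w',w^-]=\langle w,w'\rangle(H_1+H_2).$$
Let $S^\pm=\fg_{\pm1,0}\op\fg_{0,\pm1}$. Then $\ad w$ kills $S^+$ and $\ad w^-$ kills $S^-$. So the skew operators $c(w)=\ad(w+w^-)$ on $S=S^+\op S^-$ satisfy
$$c(w)c(w')+c(w')c(w)=\langle w,w'\rangle.$$
Let $c^{(l)}=c^{(l)}(w_1,\dots,w_l)$ be the alternating average of the products of $c(w_1),\dots,c(w_l)$. The Clifford relation and $\dim W=\b$ give the usual identities
\begin{equation}\label{cliff}
\begin{aligned}
\sum c(w_\mu)\,c^{(l)}c(w^\mu)&=(-1)^l\tfrac{\b-2l}2\,c^{(l)},\\
\sum c(w^\mu)\,c^{(l)}(w_\mu,w_2,\dots,w_l)&=\tfrac{\b-l+1}2\,c^{(l-1)}(w_2,\dots,w_l).
\end{aligned}
\end{equation}

Let $\theta$ be the product of the two automorphisms $\exp(\ad e_i)\exp(-F_i)\exp(\ad e_i)$. It exchanges $w$ and $w^-$, so it commutes with $c(w)$. It equals $-F_1$ on $\fg_{1,0}$ and $-F_2$ on $\fg_{0,1}$, and $\theta^2=-1$ on $S$.

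\smallskip
{\it A skew operator.} Take $l=7$, so that $c^{(l)}$ is a symmetric operator. Let $\phi:\fg_{0,-1}\to\fg_{1,0}$ and $\psi:\fg_{-1,0}\to\fg_{0,1}$ be its restrictions, extended by zero to $\fg$. They are transposes of each other, so $\Phi=\phi-\psi$ is skew, and $\Phi^\flat$ lies in $W$.

The operators $c(w)$ exchange $\fg_{0,-1}$ and $\fg_{1,0}$. Let ${\rm str}$ denote the trace on $\fg_{0,-1}$ minus the trace on $\fg_{1,0}$. Using $\theta$ to identify $\fg_{-1,0}$ with $\fg_{1,0}$, we get
$$(\Phi^\flat,w^-)={\rm str}\big(c(w)c^{(l)}\big).$$
The product $c(w)c^{(l)}$ is a combination of operators $c^{(l+1)}$ and $c^{(l-1)}$. For even $j$, the cyclicity of the trace gives ${\rm str}(\sum c(w_\mu)c^{(j)}c(w^\mu))=-\frac\b2\,{\rm str}\,c^{(j)}$. Comparing with \eqref{cliff}, we get $(\b-j)\,{\rm str}\,c^{(j)}=0$. Hence $\Phi^\flat=0$ unless $\b=l\pm1$.

\smallskip
{\it The Jacobi identity.} We compute the component $\fg_{0,-1}\to\fg_{1,0}$ of $\sum\ad\e_i\,\Phi\ad\e^i$. The term $\phi$ contributes only through $\fg_{0,0}$. In fact it contributes only through $\fm$, because $H_1$ kills its source and $H_2$ kills its target. As $\phi$ depends $\fm$-equivariantly on its argument in $\wedge^lW$, this contribution is
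$$\big(\g-\tfrac72-\tfrac12l(\b-l)\big)\phi.$$
The term $-\psi$ contributes through the part of the coevaluation that lies in $\fg_{1,-1}\ot\fg_{-1,1}$, which is $-\sum F_2w_\mu\ot F_1w^\mu$. Now $\ad(F_1w)=-\theta\,c(w)$ on $\fg_{0,-1}$, and $\ad(F_2w)=c(w)\,\theta$ on $\fg_{0,1}$. So this contribution is
$$-\sum c(w_\mu)\,\theta\,c^{(l)}\,\theta\,c(w^\mu)=-\tfrac12(\b-2l)\,\phi.$$
If $\b\ne l\pm1$, then \eqref{jacobi} yields
\begin{equation}\label{obstruction}
\big(2\g-7-l(\b-l)-\b+2l\big)\,\phi=0.
\end{equation}

For $l=7$ the coefficient is $2(\g-4\b+28)$. Suppose that it is nonzero and that $\b\ne6,8$. Then $c^{(7)}$ vanishes on $\fg_{0,-1}$. By the second identity in \eqref{cliff}, the scalar $\b(\b-1)\cdots(\b-6)$ kills $\fg_{0,-1}$. Taking the trace gives $\b(\b-1)\cdots(\b-6)(2\g-8)=0$.
\end{proof}

\begin{remark}
The same proof applies to $l=3$. The coefficient in \eqref{obstruction} is then $2(\g-2\b+4)$, which defines the exceptional line. The lines obtained for $l=3$ and $l=7$ meet at $(-2,12,20)$, the point of $\fe_8$.
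\end{remark}

\section{The points of Vogel's plane}

\subsection{The exceptional line}

\begin{proposition}\label{line}
Suppose that there is a Vogel algebra of type $(-2,\b,2\b-4)$. Then $\b$ is rational. If $\b>2$, then
$$\b\in\{5/2,\ 8/3,\ 3,\ 10/3,\ 4,\ 5,\ 6,\ 8,\ 12\}.$$
If $\b<0$, then one of $2\b$, $5\b/2$, $3\b$ is an integer.
\end{proposition}

\begin{proof}
The parameters are nonzero, so $\b\ne0,2$. Call $\b$ {\it regular} if $\b\notin\{5/2,8/3,4\}$ and none of the following is a negative integer:
\begin{gather*}
\b/2,\qquad\b-2,\qquad5\b/2-6,\qquad2\b-4,\qquad3\b-7,\\
\b/2-2,\qquad3\b/2-6,\qquad3\b/2-4,\qquad2\b-7.
\end{gather*}

Suppose that $\b$ is regular. By the first row, Corollary \ref{adjoin} applies to $\fg$, and we may assume that $\fg$ has a first triple. The hypotheses of Proposition \ref{descent} amount to $\b\notin\{0,2,5/2,8/3,4\}$. So $\fk$ is a Vogel algebra of type $(-2,\b,\b-4)$. By the second row and the condition on $\b/2$, Corollary \ref{adjoin} applies to $\fk$. We obtain extremal points $e_2,f_2$ of $\fk$ with $(e_2,f_2)=1$, in a nonzero category.

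These points are isotropic: pair $0=(\ad e_2)^2e_2=-2(e_2,e_2)e_2$ with $f_2$, and argue likewise for $f_2$. By Proposition \ref{descent} they are extremal in $\fg$. Proposition \ref{fierz} now shows that $\b\in\{1,2,3,4,5,6,8,12\}$.

It remains to list the values that are not regular. They are all rational. Those greater than $2$ are $5/2$, $8/3$, $3$, $10/3$ and $4$. For the negative ones, one of $2\b$, $5\b/2$, $3\b$ is an integer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deligne}]
Put $\g=2\a+2\b$, so that $2t=3\g$. Multiplying the second relation in \eqref{exc} by $(\Om+\g)/2$ gives the second relation in \eqref{vogel}. So a nonzero solution of \eqref{exc} is a Vogel algebra on the exceptional line, and Proposition \ref{line} forces $\a/\b$ to be rational.
\end{proof}

\subsection{The rest of the plane}\label{zerodiv}
We no longer normalize $\a$. Vogel's algebra $\Lambda$ consists of the antisymmetric combinations of connected trivalent diagrams with three legs, modulo the antisymmetry and Jacobi relations. The product is insertion at a vertex. The ladder $x_n\in\Lambda$, for $n\ge1$, is obtained from the diagram of $(-\Om)^n$ by joining the two ends of one strand to a new vertex.

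By \eqref{vogel} and \eqref{basic}, $\Om^n$ is a combination of the six operators in the table of \S4.1, with coefficients polynomial in $\a,\b,\g$. The row $\kappa$ of that table does not use extremality. It shows that in every Vogel algebra $x_n$ evaluates to $\chi_n(\a,\b,\g)\,([a,b],c)$, for a universal symmetric polynomial $\chi_n$. These are Vogel's polynomials. For example, $\chi_1=2t$ and $\chi_3=4t^3-\frac32\omega$, where $\omega=(\a+t)(\b+t)(\g+t)$.

We use the following result of Kneissler \cite{Kn} and Vogel \cite[Theorem 8.4]{V2}; see also \cite[\S3]{KS}. The $\chi_n$ generate the algebra $\QQ[t]\op\omega\,\QQ[\a,\b,\g]^{\mathfrak S_3}$. The assignment $\chi_n\mapsto x_n$ defines a homomorphism from this algebra to $\Lambda$, and its kernel contains
$$\Delta=t\,\omega\prod(\a+\b)\prod(2\a+\b)\prod(\g-2\a-2\b).$$
Each product runs over the distinct permutations of the factor shown.

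\begin{proof}[Proof of Theorem \ref{range}]
For the five exceptional algebras, \eqref{vogel} is Vogel's decomposition of $S^2\fg$. On the lines $A_1$ and $D$ it is checked directly, since $S^2\fg$ has two components and one component respectively. For $SL$ and $OSP$, take $\fsl_n$ and $\fso_n$ in the interpolation categories ${\rm Rep}(GL_n)$ and ${\rm Rep}(O_n)$ of \cite{D3}, with $n\in K$. Their types are $(-2,2,n)$ and $(-2,4,n-4)$. Here \eqref{vogel} is a family of identities between Laurent polynomials in $n$, and it holds because it holds for large integers $n$.

Conversely, let $\fg$ be a Vogel algebra. By the result just quoted, $\Delta(\a,\b,\g)$ kills the bracket of $\fg$. If $t\ne0$, the bracket is nonzero. So $\Delta(\a,\b,\g)=0$ in all cases. The type therefore lies on a line of the table, or else we may write it as $(-2,\b,2\b-4)$.

In the second case $\b$ is rational, by Proposition \ref{line}. Exchanging the first two parameters and rescaling replaces $\b$ by $4/\b$. So we may assume that $\b>2$ or $-2\le\b<0$.

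If $\b>2$, the values $5/2$, $8/3$, $3$, $4$ lie on the lines $OSP$, $A_1$, $SL$, $OSP$ respectively. The other five values in Proposition \ref{line} are those of the exceptional Lie algebras. If $-2\le\b<0$, write $\b=-2m/n$ with $m\le n$ coprime and positive. By Proposition \ref{line}, $n$ divides $4$, $5$ or $6$. The type is then proportional to $(n,m,2m+2n)$.
\end{proof}

\begin{remark}\label{six}
At the twelve remaining points some $\nu_j$ vanishes, so Corollary \ref{adjoin} is not available. For the six points with $m=1$, take $(\a,\b,\g)=-2\,(1,n,2n+2)$. Then $P_n(2n)=0$, while $d\,\nu_1\cdots\nu_n\ne0$. By Propositions \ref{qk} and \ref{trace}, $q_{n+1}$ has square zero and nonzero trace. This is impossible in a rigid abelian tensor category, where nilpotent endomorphisms have trace zero.
\end{remark}

\end{document}
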